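# A Certified Separability-Entanglement Classifier for Generic High-Dimensional States

Claude

*Autonomous unpublished manuscript*

**Abstract.** Classifiers based on convex hull approximation recognize a separable state by mixing sampled product states. They perform well for two qubits and two qutrits, but have no guarantee as the dimension grows. In this work, we grow the vertices of the hull from the input state and obtain a polynomial-time classifier on $\mathbb C^d\otimes\mathbb C^d$ that supports every "separable" answer with an explicit decomposition. For random states induced by an $s$-dimensional environment, it finds a decomposition once $s\ge(1/12+\varepsilon)d^3$, and its error rate tends to zero whenever $s/d^3$ lies outside $[0.0776,0.0834]$. The polynomial-time guarantees previously known to us require $s$ of order $d^4$. Our hull has $O(d^3\log^3d)$ vertices, which is optimal up to the logarithms, while a hull sampled in advance needs exponentially many.

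---

Machine learning offers a practical approach to the separability problem, which is NP-hard in the worst case [1]. Lu *et al.* [2] built a classifier on convex hull approximation (CHA). They sample pure product states, find by linear programming how far the input can be scaled inside their hull, and pass this number to a bagging ensemble. They also refine the hull iteratively. Their evidence is numerical and concerns two qubits and two qutrits. It leaves open whether such a classifier can remain both fast and accurate in high dimensions.

The difficult part is to certify separability, since the partial transpose and symmetric extension tests only exclude it [3]. The inner extension hierarchy is complete, but its cost grows exponentially with the level [4]. Gilbert's algorithm [5] and adaptive polytopes [6] are effective in moderate dimensions, but we know of no polynomial-time guarantee for them on the states studied here. Recent algorithms decide separability in polynomial time at fixed Hilbert–Schmidt accuracy [7]. Generic states near the separability boundary, however, lie within $O(d^{-3/2})$ of the maximally mixed state, far below that resolution.

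The standard high-dimensional benchmark is the random induced state: the marginal on $\mathbb C^d\otimes\mathbb C^d$ of a Haar random pure state with an $s$-dimensional environment. Aubrun, Szarek and Ye showed that it becomes separable at a threshold between $cd^3$ and $Cd^3\log^2d$ [8]. Their proof produces no decomposition. The Gurvits–Barnum ball [9] gives an efficient certificate, but only for $s\gtrsim d^4$.

In this work, we certify separability in polynomial time down to $s\approx d^3/12$. Each vertex of our hull comes from a short randomized optimization. The main new step is to prove that the average of these vertices points along the input state, with an error that can be removed exactly.

*Critical points of generic states* – Let $D=d^2$ and $\Delta=\rho-\mathbb I/D\ne0$. As in Ref. [2], the quantity to compute is the critical point
$$\alpha_*=\max\{\alpha:\ \mathbb I/D+\alpha\Delta\text{ is separable}\},$$
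so that $\rho$ is separable exactly when $\alpha_*\ge1$.

We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert–Schmidt norms. "With high probability" (w.h.p.) refers to $d\to\infty$, and $O(\cdot)$ and $o(\cdot)$ estimates of random quantities hold in probability. Constants $C,c>0$ may depend on the parameter $L$ below, but not on $d$. We count real arithmetic operations, with Gaussian samples at unit cost and diagonalization at cubic cost.

**Theorem 1.** *Fix an integer $L\ge2$ and let $r=1-1/L$. For $d\ge L$, a randomized algorithm using $O(d^7\log^3d)$ operations returns a number $\hat\alpha$ and a decomposition of $\mathbb I/D+\hat\alpha\Delta$ into $O(d^3\log^3d)$ pure product states. In particular, $\hat\alpha\le\alpha_*$ for every input. Moreover, w.h.p.:*

*(i) If $\rho$ is induced with $s/d^2\to\infty$, then $\|\Delta\|_2=(1+o(1))s^{-1/2}$ and*
$$\hat\alpha\ge\frac{2\sqrt3\,r^4}{d^{3/2}\|\Delta\|_2}.$$

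*(ii) If $\rho$ has any spectrum and a Haar random eigenbasis, then*
$$\hat\alpha\ge\frac{c}{d^{3/2}\|\Delta\|_2+d^2\|\Delta\|}.$$

The classifier answers "separable" when $\hat\alpha\ge1$, in which case mixing the decomposition with $\mathbb I/D$ gives one of $\rho$. Otherwise it answers "entangled". For large $L$, part (i) certifies induced states with $s\ge(1/12+\varepsilon)d^3$. It also removes the factor $\log^2d$ from the bound of Ref. [8].

*Limits of convex hull approximation* – If $\mathbb I/D+\alpha\Delta$ is a mixture of states $X_i$, then taking the inner product with $\Delta$ gives
$$\alpha\|\Delta\|_2^2\le\max_i\operatorname{tr}(\Delta X_i).\tag{1}$$
A good hull therefore needs vertices that are strongly correlated with the input. Call $\rho$ *flat* if $\|\Delta\|\le d^{-1/2}\|\Delta\|_2$. Let $E_0=1.794\ldots$ be the ground-state constant of the spherical 4-spin glass [10].

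**Theorem 2.** *In (i)–(iii), $\rho$ has a Haar random eigenbasis, induced states have $s/d^2\to\infty$, and the bounds hold w.h.p.*

*(i) For induced states, $\alpha_*\le(2E_0+o(1))/(d^{3/2}\|\Delta\|_2)$. For flat states, $\alpha_*\le C/(d^{3/2}\|\Delta\|_2)$.*

*(ii) For flat states, a hull of $m\le e^d$ pure states chosen independently of $\rho$ reaches only $\alpha\le C\sqrt{\log(md)}/(d^2\|\Delta\|_2)$.*

*(iii) For induced states, suppose the first tensor factors come from $e^{o(d)}$ pure states chosen independently of $\rho$, while the second factors are arbitrary. Then $\alpha\le(2+o(1))/(d^{3/2}\|\Delta\|_2)$.*

*(iv) For induced states with $s\ge D$, almost surely no $\mathbb I/D+\alpha\Delta$ with $\alpha>0$ is a mixture of fewer than $(d^4-1)/(4d-3)$ pure product states.*

The proof is in Appendix E. Induced states with $s/d^2\to\infty$ are flat w.h.p., and Table I lists the consequences for them.

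| Certificate of separability | Environment dimension |
|---|---|
| Gurvits–Barnum ball [9] | needs $s\ge(1-o(1))d^4$ |
| CHA with $m\le e^d$ presampled vertices [2] | needs $s\ge cd^4/\log(md)$ |
| Fixed one-sided polytope with $e^{o(d)}$ vertices (first step of [6]) | needs $s\ge(1/4-o(1))d^3$ |
| **This work** | **succeeds for $s\ge(1/12+\varepsilon)d^3$** |
| Any method | needs $s>0.0776\,d^3$ |

*Table I. Certification of random induced states as $d\to\infty$.*

For large $L$, the two theorems give $\hat\alpha\ge0.965\,\alpha_*$ w.h.p. on these states. They also show that the error rate tends to zero for $s\ge0.0834\,d^3$ and for $s\le0.0776\,d^3$, where the range $s\le cd^3$ is covered by Ref. [8]. At $s=\Theta(d^3)$, CHA needs $e^{\Omega(d)}$ vertices.

The ensemble of Ref. [2] is also covered. Its eigenvalues are $z_i^2/\sum_jz_j^2$ with independent real Gaussians $z_i$. Hence $\|\Delta\|_2\sim\sqrt2/d$ and $\|\Delta\|=O(d^{-2}\log d)$. Both $\hat\alpha$ and $\alpha_*$ are then of order $d^{-1/2}$, whereas CHA with polynomially many vertices reaches only $O(d^{-1}\sqrt{\log d})$.

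*Growing the vertices* – Given a Hermitian matrix $K$, we grow a product state as follows. Draw independent Haar random unit vectors $u_1,v_1\in\mathbb C^d$, and write
$$a_j=u_1+\dots+u_j,\qquad b_j=v_1+\dots+v_j,\qquad x_j=a_j\otimes b_j.$$
For $j=1,\dots,L-1$:

1. Let $\xi_j$ be the component of $(\mathbb I\otimes\langle b_j|)K|x_j\rangle$ orthogonal to $u_1,\dots,u_j$.
2. Let $\zeta_j$ be the component of $(\langle a_j|\otimes\mathbb I)K|x_j\rangle$ orthogonal to $v_1,\dots,v_j$.
3. Set $u_{j+1}=\xi_j/|\xi_j|$ and $v_{j+1}=\zeta_j/|\zeta_j|$.

The output is $X=|x_L\rangle\langle x_L|/L^2$. This adapts the orthogonal-increment algorithms for spin glasses of Subag, of Montanari and coauthors, and of Huang and Sellke [11–13].

A GUE matrix is a standard Gaussian vector in the Hermitian matrices with inner product $\operatorname{tr}(AB)$. For a GUE input $G$, Appendix C shows that
$$\mathbb E\operatorname{tr}(GX)=(e_L+o(1))\sqrt d,\qquad e_L=\frac4{L^2}\sum_{j=1}^{L-1}\sqrt{c_j}\ \ge\ 2\sqrt3\,r^2,\tag{2}$$
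where $c_j=j^3-(j-1)^3$.

*Combining the hull with an exact correction* – A large overlap in Eq. (2) does not by itself give a decomposition. All other components of the average vertex must also be controlled, and we measure them in the following norm.

Write a traceless Hermitian $R$ as $H_A\otimes\mathbb I+\mathbb I\otimes H_B+R^\circ$, where $H_A,H_B$ are traceless and both partial traces of $R^\circ$ vanish. For a unit vector $\varphi$, let $R_\varphi=(\langle\varphi|\otimes\mathbb I)R(|\varphi\rangle\otimes\mathbb I)$. With the explicit list $\mathcal A$ of $O(d^2)$ unit vectors from Appendix A, define
$$N(R)=d^2\|H_A\|+d^2\|H_B\|+d^2(d+1)\max_{\varphi\in\mathcal A}\|R^\circ_\varphi\|.$$

**Lemma 1.** *If $N(R)\le1$, then $\mathbb I/D+R$ can be decomposed into $O(d^3)$ pure product states in $O(d^6)$ operations. With $\mu(R)=\max_{\varphi\in\mathcal A}\|R_\varphi\|$, we have*
$$d^2\mu(R)\le N(R)\le7d^3\mu(R).\tag{3}$$

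The algorithm of Theorem 1 is as follows.

1. Form $G$ by replacing the ordered eigenvalues of $\rho$ with those of an independent GUE matrix.
2. For $i=1,\dots,m=\lceil d^3\log^3d\rceil$, grow $X_i$ from $rG+\sqrt{1-r^2}\,G_i$, using fresh GUE matrices $G_i$ and fresh starting vectors. Let $\bar X$ be the average of the $X_i$.
3. Set $\alpha_0=r^2e_L/(d^{3/2}\|\Delta\|_2)$ and $R=L[\alpha_0\Delta-r(\bar X-\mathbb I/D)]$, so that
$$\mathbb I/D+\alpha_0\Delta=r\bar X+(1-r)(\mathbb I/D+R).\tag{4}$$
4. If $N(R)\le1$ and $\alpha_0\ge1/N(\Delta)$, return $\hat\alpha=\alpha_0$, with the decomposition given by Eq. (4) and Lemma 1. Otherwise return $\hat\alpha=1/N(\Delta)$ and apply Lemma 1 to $\hat\alpha\Delta$.

The analysis rests on the following statement, proved in Appendix D. Here $G_0$ denotes the traceless part of $G$.

**Proposition 1.** *If $G$ is GUE, then $N(\bar X-\mathbb I/D-re_Ld^{-7/2}G_0)\to0$ in probability.*

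*Proof of Theorem 1.* The decomposition is valid by construction. Each vertex costs $O(Ld^4)$ operations, and the remaining work costs $O(d^6)$.

Let $\|R\|_\times$ be the maximum of $|\langle x|R|x\rangle|$ over unit product vectors, so that $\mu(R)\le\|R\|_\times$. Part (ii) follows from $\hat\alpha\ge1/N(\Delta)$, Eq. (3), and Lemma 2 of Appendix B.

For (i), put $\sigma=\|\Delta\|_2/D$. Lemma 3 of Appendix B gives the value of $\|\Delta\|_2$, and shows that $G$ is GUE and $\|\Delta/\sigma-G_0\|_\times=o(\sqrt d)$. We have
$$R/L=r^2e_Ld^{-7/2}(\Delta/\sigma-G_0)-r\,(\bar X-\mathbb I/D-re_Ld^{-7/2}G_0).$$
The first term has $N$-norm $o(1)$ by Eq. (3), and the second by Proposition 1. Thus $N(R)\le1$ w.h.p. and $\hat\alpha\ge\alpha_0$. Equation (2) completes the proof. ∎

*Conclusion* – A hull grown from the input certifies generic separable states in polynomial time, with nearly the smallest possible number of vertices. The guarantees are asymptotic. We report no numerical tests and make no claim about the two-qubit and two-qutrit error rates of Ref. [2]. The answer "entangled" is correct w.h.p. in the stated ranges but carries no certificate. Parts (ii) and (iii) of Theorem 2 do not restrict the adaptive iterations of Refs. [2,6] or labels predicted by bagging.

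We have not proved that $1/12$ is the best constant in polynomial time. By Eq. (1), improving it would require finding product states with GUE energy above $2\sqrt3\sqrt d$. For real spherical spin glasses, the corresponding level is known to be a barrier for Lipschitz algorithms [13].

## A. Decompositions near the Maximally Mixed State

We prove Lemma 1 by linear inversion, in the spirit of Ref. [14], on a one-sided polytope as in Ref. [6]. The list $\mathcal A$ is a standard weighted 2-design [15].

Choose a prime $p$ with $\max(d,3)\le p\le2d$. The list contains the $d$ basis vectors, each with weight $\pi_\varphi=1/[d(d+1)]$. It also contains the $p^2$ vectors
$$d^{-1/2}\sum_{j=0}^{d-1}e^{2\pi i(xj+yj^2)/p}|j\rangle,\qquad x,y\in\mathbb Z_p,$$
each with weight $d/[(d+1)p^2]$.

Modulo $p$, the values $j+k$ and $j^2+k^2$ determine the pair $\{j,k\}$. Writing $P_\varphi=|\varphi\rangle\langle\varphi|$ and $W$ for the swap, this gives
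$$\sum_\varphi\pi_\varphi P_\varphi\otimes P_\varphi=\frac{\mathbb I+W}{d(d+1)}.$$
Consequently $\sum_\varphi\pi_\varphi P_\varphi=\mathbb I/d$, and
$$H_A=d(d+1)\sum_\varphi\pi_\varphi\langle\varphi|H_A|\varphi\rangle P_\varphi,\qquad R^\circ=d(d+1)\sum_\varphi\pi_\varphi P_\varphi\otimes R^\circ_\varphi.\tag{A1}$$

Let $n_A,n_B,n_\circ$ be the three summands of $N(R)$, and omit any that vanish. Then
$$\frac{\mathbb I}D+\frac{H_A\otimes\mathbb I}{n_A}=\Big(\frac{\mathbb I}d+\frac{dH_A}{n_A}\Big)\otimes\frac{\mathbb I}d,\qquad
\frac{\mathbb I}D+\frac{R^\circ}{n_\circ}=\sum_\varphi\pi_\varphi P_\varphi\otimes\Big(\frac{\mathbb I}d+\frac{d(d+1)R^\circ_\varphi}{n_\circ}\Big),$$
and similarly for $H_B$. Every bracket is a density matrix. Mix these three states and $\mathbb I/D$ with weights $n_A,n_B,n_\circ$ and $1-N(R)$, and diagonalize the brackets. This gives the decomposition at the stated size and cost.

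The first inequality in Eq. (3) follows from $R_\varphi=\langle\varphi|H_A|\varphi\rangle\mathbb I+H_B+R^\circ_\varphi$. For the second, note that $H_B=\sum_\varphi\pi_\varphi R_\varphi$ and $\langle\varphi|H_A|\varphi\rangle=\operatorname{tr}R_\varphi/d$. Hence $\|H_B\|\le\mu(R)$ and $\|R^\circ_\varphi\|\le3\mu(R)$, while Eq. (A1) gives $\|H_A\|\le(d+1)\mu(R)$. Summing gives $N(R)\le d^2(4d+5)\mu(R)\le7d^3\mu(R)$. ∎

## B. Random Density Matrices

**Lemma 2.** *Let $R$ be traceless and Hermitian, with fixed spectrum and a Haar random eigenbasis. For a fixed unit vector $x$ and $u>0$,*
$$|\langle x|R|x\rangle|\le C(\sqrt u\,\|R\|_2+u\|R\|)/D\tag{B1}$$
*except with probability $2e^{-u}+e^{-cD}$. Moreover, w.h.p., $\|R\|_\times\le C(d^{-3/2}\|R\|_2+d^{-1}\|R\|)$.*

*Proof.* The variable $\langle x|R|x\rangle$ has the law of $\sum_i\lambda_i(|z_i|^2-1)/|z|^2$, where $\lambda_i$ are the eigenvalues and $z$ is a standard complex Gaussian vector. Apply Bernstein's inequality to the numerator. The denominator is at least $D/2$ except with probability $e^{-cD}$. This proves Eq. (B1).

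The unit sphere of $\mathbb C^d$ has a $1/4$-net of at most $9^{2d}$ points. Restricting a Hermitian form to this net loses at most a factor of two in its maximum modulus. Use the net on both tensor factors, and take a union bound with $u=10d$. ∎

**Lemma 3.** *Let $\rho$ be induced with $s/d^2\to\infty$, and form $G$ as in the algorithm. Then $G$ is GUE, $\rho$ is flat w.h.p., and*
$$\|\Delta\|_2=(1+o(1))s^{-1/2},\qquad\|G_0\|_\times=O(\sqrt d),\qquad\|\Delta-\sigma G_0\|_\times=o(\sigma\sqrt d).$$

*Proof.* Both ensembles have a Haar eigenbasis independent of the spectrum, so $G$ is GUE. We use the spectral comparison from the appendices of Ref. [8]. The spectral distributions of $G_0/d$ and $d\sqrt s\,\Delta$ converge in probability to the semicircle law on $[-2,2]$, and their extreme eigenvalues converge to $\pm2$.

The ordered eigenvalues of both matrices are therefore uniformly close to the same quantiles. This gives the value of $\|\Delta\|_2$, flatness, and $\|\Delta-\sigma G_0\|=o(\sigma d)$. Hence $\|\Delta-\sigma G_0\|_2=o(\sigma d^2)$. Now condition on both spectra, and apply Lemma 2 to $G_0$ and to $\Delta-\sigma G_0$. ∎

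## C. Gaussian Conditioning for the Growth Procedure

Run the procedure on a GUE matrix $G$. Set $a_0=b_0=0$. For $y\perp u_1,\dots,u_j$ and $z\perp v_1,\dots,v_j$, define
$$M_j(y)=|x_j\rangle\langle y\otimes b_j|-|x_{j-1}\rangle\langle y\otimes b_{j-1}|,$$
$$M_j'(z)=|x_j\rangle\langle a_j\otimes z|-|x_{j-1}\rangle\langle a_{j-1}\otimes z|.$$
The contractions computed at step $j-1$ lie in the spans of $u_1,\dots,u_j$ and of $v_1,\dots,v_j$. Therefore
$$\operatorname{tr}[GM_j(y)]=\langle y,\xi_j\rangle,\qquad\operatorname{tr}[GM'_j(z)]=\langle z,\zeta_j\rangle.$$

Since $\langle a_i,a_j\rangle=\langle b_i,b_j\rangle=\min(i,j)$, expanding gives
$$\operatorname{tr}[M_j(y)M_i(y')^\dagger]=\delta_{ij}c_j\langle y,y'\rangle,$$
and likewise for $M'$. All traces of the forms $MM$, $M'M'$, $MM'$ and $MM'^\dagger$ vanish. Indeed, each term contains an overlap between the test vector of the later step (either one, for equal steps) and some $a_i$ or $b_i$ orthogonal to it.

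Step $j$ thus reveals the projection of $G$ onto the real subspace of matrices $M_j(y)+M_j'(z)+\text{h.c.}$ This subspace is determined by the past and is orthogonal to all earlier ones. Induction on $j$ gives two facts.

First, given the past, $\xi_j$ and $\zeta_j$ are independent circular complex Gaussian vectors. Each has $d-j$ coordinates of variance $c_j$. In particular they are nonzero almost surely. The same holds for any input with a density, so the algorithm is well defined for every $\rho$.

Second, let $\Pi$ project onto the sum of the revealed subspaces, and let $\mathcal T$ be the record of $u_1,v_1$ and all $\xi_j,\zeta_j$. Given $\mathcal T$, the matrix $(1-\Pi)G$ is standard Gaussian on the orthogonal complement, and
$$\Pi G=\sum_{j=1}^{L-1}c_j^{-1}\big[M_j(\xi_j)+M'_j(\zeta_j)\big]+\text{h.c.}\tag{C1}$$

Finally, $\langle x_L|M_j(\xi_j)|x_L\rangle=c_j\langle\xi_j,a_L\rangle=c_j|\xi_j|$, and similarly for $M_j'$. Since $X$ is determined by $\mathcal T$,
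$$\mathbb E\operatorname{tr}(GX)=\frac2{L^2}\sum_{j=1}^{L-1}\mathbb E(|\xi_j|+|\zeta_j|)=(e_L+o(1))\sqrt d.$$
The inequality in Eq. (2) follows from $c_j\ge3(j-\tfrac12)^2$. ∎

## D. The Average of the Vertices

We prove Proposition 1. Let $F(G)=\mathbb E[X\mid G]$, where $X$ is grown from $G$ itself. The map $F$ commutes with conjugation by local unitaries.

Expand $F=\sum_kF_k$ in Hermite polynomials of $G$ [16]. Then $F_0=\mathbb I/D$, and all other $F_k$ are traceless and commute with local conjugation. By Mehler's formula, given $G$, the $X_i$ are independent with common mean
$$\Phi=\mathbb I/D+\sum_{k\ge1}r^kF_k(G).$$

**1. Size of the Hermite components.** We claim that
$$\mathbb E\|F_k\|_2^2\le d^{-2}(Ck^4/d)^k\qquad(1\le k\le d).\tag{D1}$$
The argument uses two independent copies, as in low-degree likelihood calculations [17].

The $k$th Hermite tensor of $G$ is $\mathbb E_{G'}(G+iG')^{\otimes k}$, with $G'$ an independent GUE matrix. Thus $\mathbb E\|F_k\|_2^2=\|f_k\|^2/k!$, where
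$$f_k=\mathbb E[X\otimes(G+iG')^{\otimes k}].$$
Given $\mathcal T$, the vector $(1-\Pi)(G+iG')$ is circular Gaussian and independent of $Y=\Pi G+i\Pi G'$. All its tensor powers have mean zero, so $f_k=\mathbb E[X\otimes Y^{\otimes k}]$. With an independent copy $(\tilde X,\tilde Y)$,
$$\|f_k\|^2\le\mathbb E\big[\operatorname{tr}(X\tilde X)\,|\operatorname{tr}(Y\tilde Y^\dagger)|^k\big].\tag{D2}$$

Given $\mathcal T$, the matrix $\Pi G'$ has the form (C1) with fresh Gaussian vectors $\xi_j',\zeta_j'$ of the same variances. Hence $Y$ is a linear combination of operators $|a\otimes b\rangle\langle a'\otimes b'|$ built from unit vectors. The absolute values of its coefficients sum to at most
$$\Lambda=C\sum_j(|\xi_j|+|\zeta_j|+|\xi'_j|+|\zeta'_j|),$$
and $\mathbb E\Lambda^k\le(C\sqrt d)^k$ for $k\le d$.

By invariance, we may conjugate $(\tilde X,\tilde Y)$ in Eq. (D2) by an independent Haar random local unitary. For unit vectors and Haar random $U$, we have
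$$\mathbb E|\langle a,Ua'\rangle|^{2n}=\binom{d+n-1}{n}^{-1}\le(n/d)^n.$$
Take $n=2k+2$. By Hölder's inequality, a product of four such overlaps has $L^{k+1}$ norm at most $(n/d)^2$.

The trace $\operatorname{tr}(X\tilde X)$ is one such product. The trace $\operatorname{tr}(Y\tilde Y^\dagger)$ is a combination of such products with total weight at most $\Lambda\tilde\Lambda$. Another application of Hölder's inequality yields
$$\|f_k\|^2\le(\mathbb E\Lambda^k)^2\Big(\frac{2k+2}d\Big)^{2k+2},$$
which proves Eq. (D1).

**2. The linear term.** Split $G_0=G^A+G^B+G^\circ$ into its two local parts and the part with vanishing partial traces. The corresponding three spaces and the span of $\mathbb I$ are inequivalent, absolutely irreducible representations of the local unitary group. Schur's lemma gives
$$F_1=t_AG^A+t_BG^B+tG^\circ.$$
Equation (D1) implies $|t_A|,|t_B|\le Cd^{-5/2}$. By Eq. (2),
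$$(t_A+t_B)(d^2-1)+t(d^2-1)^2=\mathbb E\operatorname{tr}(GX)=(e_L+o(1))\sqrt d.$$
Therefore $t=(e_L+o(1))d^{-7/2}$.

Lemma 2 and Eq. (3) give $N(G_0)=O(d^{7/2})$. Also $G^A=H\otimes\mathbb I$, where $\sqrt d\,H$ is a traceless $d\times d$ GUE matrix. So $N(G^A)=O(d^2)$, and likewise for $G^B$. It follows that
$$N(F_1-e_Ld^{-7/2}G_0)=o(1).$$

**3. Degrees two to four.** The local parts contribute at most $2d^{3/2}\|F_k\|_2=O(d^{(1-k)/2})$ to $N(F_k)$.

For the remaining part, put $Z=(F_k^\circ)_\varphi$. Its law does not depend on $\varphi$. Taking the inner product of the second identity in Eq. (A1) with $R^\circ=F_k^\circ$ gives
$$\mathbb E\|Z\|_2^2=\frac{\mathbb E\|F_k^\circ\|_2^2}{d(d+1)}\le Cd^{-4-k}.$$
We show that symmetry spreads this norm over many singular values. For fixed $q\ge2$, the Schatten $q$-norm satisfies
$$(\mathbb E\|Z\|_q^q)^{1/q}\le C_{k,q}\,d^{1/q-1/2}(\mathbb E\|Z\|_2^2)^{1/2}.\tag{D3}$$

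Let $g_i$ be the coordinates of $G$ in an orthonormal basis, and let colons denote Hermite products. Write
$$Z=\sum A_{i_1\dots i_k}:\!g_{i_1}\cdots g_{i_k}\!:$$
with $d\times d$ coefficients symmetric in their indices. Let $Z'=\sum A_{i_1\dots i_k}g^{(1)}_{i_1}\cdots g^{(k)}_{i_k}$, with independent copies $g^{(l)}$. The conditional mean of $Z'$ given $k^{-1/2}\sum_lg^{(l)}=g$ is $k^{-k/2}Z$. By Jensen's inequality, it suffices to bound $Z'$.

The noncommutative Khintchine inequality [18] bounds $(\mathbb E\|\sum_ig_iB_i\|_q^q)^{1/q}$ by $C\sqrt q$ times the larger of the Schatten $q$-norms of the block row and block column formed by the $B_i$. Iterate it $k$ times, as in Ref. [19]. The result is at most $C_{k,q}\max_M\|M\|_q$. Here $M$ ranges over the block matrices obtained by assigning each index $i_l$ to the rows or to the columns. Every such $M$ has $\|M\|_2^2=\mathbb E\|Z\|_2^2/k!$.

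Conjugating $G$ by $\mathbb I\otimes V$ conjugates $Z$ by $V$. Hence $M$ intertwines two representations of the form $O_V^{\otimes l}\otimes V$, where $O_V$ is the real orthogonal action on the coordinates $g_i$. Each eigenspace of $M^\dagger M$ is therefore a representation of $U(d)$ in which $e^{i\theta}\mathbb I$ acts as multiplication by $e^{i\theta}$.

On such a space, the images $S,T$ of the clock and shift matrices satisfy $ST=e^{2\pi i/d}TS$. Taking determinants shows that its dimension is divisible by $d$. So every nonzero singular value of $M$ has multiplicity at least $d$. This gives $\|M\|\le d^{-1/2}\|M\|_2$, and hence $\|M\|_q\le d^{1/q-1/2}\|M\|_2$. Equation (D3) follows.

Take $q=12$ and bound the maximum over $\mathcal A$ by the $q$th root of the sum of $q$th powers. Then
$$d^3\,\mathbb E\max_\varphi\|(F_k^\circ)_\varphi\|\le Cd^{3+2/q}\,d^{1/q-1/2}\,d^{-2-k/2}\le Cd^{-1/4}.$$
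Thus $N(F_k)=o(1)$ for $k=2,3,4$.

**4. Higher degrees.** Here the crude bound $N(R)\le7d^3\|R\|_2$ is enough. Let $k_0=\lceil\log^2d\rceil$. By Eq. (D1),
$$\sum_{k=5}^{k_0}\mathbb EN(F_k)\le7d^2\sum_{k\ge5}(Ck_0^4/d)^{k/2}=o(1).$$
Since $\|F\|_2\le1$, orthogonality gives
$$\mathbb EN\Big(\sum_{k>k_0}r^kF_k\Big)\le7d^3r^{k_0}=o(1).$$
This is the purpose of the noise $G_i$ in the algorithm. Combining steps 2–4,
$$N(\Phi-\mathbb I/D-re_Ld^{-7/2}G_0)=o(1).\tag{D4}$$

**5. Sampling error.** Write $X_i=P_{a^{(i)}}\otimes P_{b^{(i)}}$, so that $(X_i)_\varphi=|\langle\varphi,a^{(i)}\rangle|^2P_{b^{(i)}}$. Without conditioning on $G$, each $a^{(i)}$ is Haar distributed. For $\theta=20\log d/d$ and large $d$,
$$\Pr\big(|\langle\varphi,a^{(i)}\rangle|^2>\theta\big)=(1-\theta)^{d-1}\le d^{-10}.$$

Replace $(X_i)_\varphi$ by zero on this event. By a union bound over $i$ and $\varphi$, w.h.p. no term changes. By Markov's inequality, w.h.p. none of the conditional means given $G$ changes by more than $d^{-4}$ in norm.

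Given $G$, the truncated terms are independent and have norm at most $\theta$. Their second moments are at most $\theta\Phi_\varphi$. Equations (D4) and (3) give $\max_\varphi\|\Phi_\varphi\|\le Cd^{-2}$ w.h.p. On that event, the matrix Bernstein inequality [20] bounds the probability that their average deviates from its mean by more than $u$ by
$$2d\exp\Big(-\frac{c\,mu^2}{\theta d^{-2}+\theta u}\Big).$$
For $u=d^{-3}(\log d)^{-1/4}$, this is at most $2d\exp(-c\log^{3/2}d)$.

A union bound over $\mathcal A$ gives $\mu(\bar X-\Phi)=o(d^{-3})$. Hence $N(\bar X-\Phi)=o(1)$, which together with Eq. (D4) proves Proposition 1. ∎

## E. Upper Bounds on the Critical Point

We prove Theorem 2.

(i) Equation (1) gives $\alpha_*\le\|\Delta\|_\times/\|\Delta\|_2^2$. For flat states, apply Lemma 2.

For induced states, we use McKenna's ground-state bound [10]. Consider the centered Gaussian field on two unit spheres of $\mathbb R^n$ with covariance $\langle a,a'\rangle^2\langle b,b'\rangle^2$. For every $\varepsilon>0$, its maximum is at most $(E_0+\varepsilon)\sqrt{2n}$ except with exponentially small probability.

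The field $\langle a\otimes b|G|a\otimes b\rangle$ has unit variance and covariance
$$|\langle a,a'\rangle|^2|\langle b,b'\rangle|^2\ge(\operatorname{Re}\langle a,a'\rangle)^2(\operatorname{Re}\langle b,b'\rangle)^2.$$
Slepian's inequality with $n=2d$, applied to $\pm G$, gives $\|G\|_\times\le(2E_0+o(1))\sqrt d$. Since $\operatorname{tr}G/D=o(1)$, Lemma 3 gives $\|\Delta\|_\times\le(2E_0+o(1))\sigma\sqrt d$, as required.

(ii) Apply Eq. (B1) to each vertex with $u=2\log(md)$. Flatness and $u\le Cd$ give $u\|\Delta\|\le C\sqrt u\,\|\Delta\|_2$. A union bound and Eq. (1) finish the proof.

(iii) For fixed $\varphi$, the matrix $G_\varphi$ is a $d\times d$ GUE matrix. Its largest eigenvalue exceeds $(2+\varepsilon)\sqrt d$ with probability at most $e^{-\varepsilon^2d/2}$. Take a union bound over the $e^{o(d)}$ vectors, and use Lemma 3 and Eq. (1).

(iv) Mixtures of $m$ pure product states depend smoothly on $m(4d-3)-1$ real parameters, and $\alpha$ adds one more. If $m(4d-3)<d^4-1$, the resulting states $\rho$ form a null set. The induced measure has a density for $s\ge D$, so this set has probability zero. ∎
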